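# Non-vanishing of Invariant Bilinear Pairings

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies when an invariant bilinear pairing on a flag variety survives restriction to a subgroup. Belkale and Kumar conjectured that if a tensor product of irreducible modules of a semisimple group $G$ has a non-zero invariant, then so does the product with the restricted highest weights for the fixed group of any diagram automorphism. We prove this conjecture. More precisely, we show that every non-zero space of pairings survives restriction to a reductive subgroup if and only if the Lie algebra of the subgroup contains a regular nilpotent element of $\mathfrak g$. The proof describes pairings by singular vectors in the dual of a bi-Verma module and evaluates them on one rational curve. Squaring the same singular vectors determines all products of irreducible submodules in the coordinate rings of symmetric and skew matrices. In particular, a structure constant of the zonal polynomials is non-zero exactly when the corresponding Littlewood–Richardson coefficient is.

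## Constants and notation used throughout

1. $G$: a connected reductive complex group with Lie algebra $\mathfrak g$.
2. $B=TU$ and $B^-$: opposite Borel subgroups; $\mathfrak t$ and $\mathfrak u$ are the Lie algebras of $T$ and $U$.
3. $\alpha_1,\dots,\alpha_l$: the simple roots, with root vectors $e_i$ and $x_i(t)=\exp(te_i)$.
4. $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$: the number over the $i$-th node of a weight $\lambda$.
5. $\mathbb V_\lambda$: the irreducible $G$-module of highest weight $\lambda$.
6. $X=G/B^-$: the flag variety, with base point $o$.
7. $\mathcal O(\lambda)$: the line bundle on $X$ whose sections are the functions with $f(gb)=\lambda(b)^{-1}f(g)$ for $b\in B^-$. The action is $(g.f)(h)=f(g^{-1}h)$, and $\Gamma(\mathcal O(\lambda))=\mathbb V_\lambda$ for dominant $\lambda$.
8. $R_i,L_i$: the derivations of $\mathbb C[U]$ given by $R_if(u)=\frac{d}{dt}f(ux_i(t))|_{t=0}$ and $L_if(u)=\frac d{dt}f(x_i(t)u)|_{t=0}$.
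9. $\mathbb C[U]_\beta$: the functions with $\varphi(tut^{-1})=\beta(t)\varphi(u)$ for all $t\in T$.
10. $c^\nu_{\lambda\mu}$: the multiplicity of $\mathbb V_\nu$ in $\mathbb V_\lambda\otimes\mathbb V_\mu$.

## Introduction

### What this is all about

The $27$-dimensional module of $E_6$ carries an invariant cubic form, and so does the $26$-dimensional module of the subgroup $F_4$. The second form is the restriction of the first. It is not obvious that the restriction is non-zero, because one passes to a proper subspace in each argument.

It is natural to ask whether this always works. Let $G$ be semisimple and simply connected, let $\sigma$ be a diagram automorphism and put $K=G^\sigma$. Write $\bar\lambda$ for the restriction of a weight to the maximal torus of $K$, and $\mathbb W_{\bar\lambda}$ for the irreducible $K$-module with this highest weight.

**Conjecture (Belkale and Kumar [2], see also [11]).** *If $(\mathbb V_{\lambda^1}\otimes\dots\otimes\mathbb V_{\lambda^r})^G\neq0$, then $(\mathbb W_{\bar\lambda^1}\otimes\dots\otimes\mathbb W_{\bar\lambda^r})^K\neq0$.*

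Belkale and Kumar proved this for $\mathrm{Sp}_{2n}\subset\mathrm{SL}_{2n}$ and $\mathrm{SO}_{2n+1}\subset\mathrm{SL}_{2n+1}$. They used a transversality theorem for Schubert varieties attached to isotropic flags, which Sottile [18] reproved with the osculating flags of the rational normal curve.

For the remaining pairs
$$\mathrm{Spin}_{2n-1}\subset\mathrm{Spin}_{2n},\qquad F_4\subset E_6,\qquad G_2\subset \mathrm{Spin}_8,$$
the comparison of eigencones by Braley [3] and Lee [12] gives the conclusion after all weights are multiplied by some positive integer. Hong and Shen [7] proved a related transfer of invariants to the group with the dual folded root system. To our knowledge the conjecture itself has remained open for these three families.

A second question has the same flavour. The algebras $\mathrm{Sym}(S^2\mathbb C^n)$ and $\mathrm{Sym}(\Lambda^2\mathbb C^n)$ are multiplicity free, and multiplication is an invariant pairing between their irreducible summands. Graham and Hunziker [6] asked whether every summand that occurs in the tensor product of two others also occurs in their product. Building on Ruitenburg [17], they showed for these two families that this would follow from Stanley's conjecture on Jack polynomials [19]. Bravi and Gandini [4] later proposed a more general rule, again relying on that conjecture. We answer the question for both families unconditionally.

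In Kroeske's thesis [10], an invariant bilinear differential pairing is a singular vector in a *bi-Verma module*. Our description of pairings is similar, but lies in the dual module. The singular vectors then become polynomials on $U$, and polynomials can be restricted, evaluated and squared.

### A warm-up on the Riemann sphere

For $G=\mathrm{SL}_2$, the sections of $\mathcal O(q)\boxtimes\mathcal O(q')$ are the polynomials $s(z_1,z_2)$ of degrees at most $q$ and $q'$. The singular vectors are the multiples of
$$s(z_1,z_2)=(z_1-z_2)^M,\qquad 0\le M\le\min(q,q').$$
The corresponding pairing is the $M$-th transvectant. It is detected by the single value $s(1,0)=1$.

We will see that the general case is no worse. Every component of every tensor product has a singular vector that restricts to a non-zero multiple of $(z_1-z_2)^M$ on one fixed Riemann sphere in $X$.

### Outline and achievements of this paper

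The first chapter contains the background. The results of the other two chapters are:

1. A characterization of the subgroups to which all non-zero spaces of pairings restrict non-trivially (Main result 1).
2. The conjecture of Belkale and Kumar in all types and for any number of factors (Corollary 1).
3. The product rule for symmetric and skew matrices (Main result 2), and the support of products of zonal polynomials (Corollary 2).

## 1. Background

The material in this chapter is known. We include the short proofs because the precise form of the statements matters.

### 1.1 Singular vectors as polynomials

The bi-Verma module of [10] consists of the bidifferential functionals at $(o,o)$ on sections of $\mathcal O(\lambda)\boxtimes\mathcal O(\mu)$. Its restricted dual is the space of sections over the big cell, which is $\mathbb C[U\times U]$. This dual contains $\mathbb V_\lambda\otimes\mathbb V_\mu$, and we first identify that subspace.

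**Lemma 1.** *For dominant $\lambda$, restriction to $U$ identifies $\mathbb V_\lambda$ with*
$$\{f\in\mathbb C[U]\;:\;R_i^{\lambda_i+1}f=0\text{ for all }i\}.$$

*Proof.* Let $U_i\subset U$ be the unipotent radical of the $i$-th minimal parabolic subgroup, so that $U=U_i\,x_i(\mathbb C)$. The closure $C_i$ of $x_i(\mathbb C)o$ is a projective line. The map $U_i\times C_i\to X$ is an open embedding with image $Uo\cup Us_io$, and $\mathcal O(\lambda)$ pulls back to the bundle of degree $\lambda_i$ on the factor $C_i$.

Hence $f$ extends across $Us_io$ if and only if $t\mapsto f(ux_i(t))$ has degree at most $\lambda_i$ for all $u$. This is the condition $R_i^{\lambda_i+1}f=0$. The union of these $l$ open sets has a complement of codimension at least two, so the lemma follows. ∎

**Definition 1.** For dominant weights $\lambda,\mu,\nu$ and $\beta=\lambda+\mu-\nu$, put
$$\mathbb P(\lambda,\mu;\nu)=\{\varphi\in\mathbb C[U]_\beta\;:\;R_i^{\lambda_i+1}\varphi=L_i^{\mu_i+1}\varphi=0\text{ for all }i\}.$$

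**Proposition 1.** *The formula*
$$s_\varphi(u_1,u_2)=\varphi(u_2^{-1}u_1)$$
*identifies $\mathbb P(\lambda,\mu;\nu)$ with the space of singular vectors of weight $\nu$ in $\mathbb V_\lambda\otimes\mathbb V_\mu$. In particular, its dimension is $c^\nu_{\lambda\mu}$.*

*Proof.* A function on $U\times U$ is invariant under the diagonal left action of $U$ if and only if it has the form $s_\varphi$. For $t\in T$ we have
$$(t.s)(u_1,u_2)=(\lambda+\mu)(t)\,s(t^{-1}u_1t,\,t^{-1}u_2t).$$
So $s_\varphi$ has weight $\nu$ if and only if $\varphi\in\mathbb C[U]_\beta$. Finally,
$$s_\varphi(u_1x_i(t),u_2)=\varphi(u_2^{-1}u_1x_i(t)),\qquad s_\varphi(u_1,u_2x_i(t))=\varphi(x_i(-t)u_2^{-1}u_1).$$
Lemma 1, applied in each variable, now gives the two sets of conditions. ∎

**Remark.** This is a form of the multiplicity formula of Parthasarathy, Ranga Rao and Varadarajan [16]. By complete reducibility, $\mathbb P(\lambda,\mu;\nu)$ is dual to the space of invariant pairings $\mathbb V_\lambda\times\mathbb V_\mu\to\mathbb V_\nu$.

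### 1.2 A positive basis

We need one deep result.

**Theorem 1 ([13], [1]).** *There is a basis $\mathcal B$ of $\mathbb C[U]$ that consists of weight vectors, contains the constant function $1$, and has the following properties.*

1. *For all $i$ and $m$, each of $\ker R_i^m$ and $\ker L_i^m$ is spanned by a subset of $\mathcal B$.*
2. *For $b\in\mathcal B$, the function $R_ib$ is a linear combination of elements of $\mathcal B$ with non-negative coefficients.*

If $\mathfrak g$ is simply laced, one can take the basis dual to Lusztig's canonical basis of $\mathfrak U(\mathfrak u)$ at $q=1$. The two kernels are the annihilators of $\mathfrak U(\mathfrak u)e_i^m$ and $e_i^m\mathfrak U(\mathfrak u)$, so the two properties follow from [13, Theorems 14.3.2 and 14.4.13].

In all types one can take the Mirković–Vilonen basis. Baumann, Kamnitzer and Knutson [1] show that it is biperfect, which gives the first property. They also show that the $e_i$ act on it through intersection multiplicities, which gives the second.

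Any two choices of the root vectors $e_i$ are conjugate under $T$. So Theorem 1 holds for every choice.

## 2. Restriction of pairings

In this chapter we prove the conjecture. We first show that one point of $U$ detects every non-zero space $\mathbb P(\lambda,\mu;\nu)$, and then that the relevant subgroups contain this point.

### 2.1 The principal sphere

Put $e=e_1+\dots+e_l$. The following lemma is an instance of Lusztig's total positivity [14].

**Lemma 2.** *For every $b\in\mathcal B$ we have $b(\exp e)>0$.*

*Proof.* Let $b\in\mathbb C[U]_\beta$ and let $M$ be the height of $\beta$. Each $R_i$ maps $\mathbb C[U]_\gamma$ to $\mathbb C[U]_{\gamma-\alpha_i}$, and a function of non-zero weight vanishes at $1$. Taylor's formula along $t\mapsto\exp(te)$ therefore gives
$$b(\exp e)=\frac1{M!}\sum_{i_1,\dots,i_M}(R_{i_1}\cdots R_{i_M}b)(1).$$

By Theorem 1, each $R_{i_1}\cdots R_{i_M}b$ is a non-negative combination of elements of $\mathcal B$. The only element of $\mathcal B$ that does not vanish at $1$ is the constant function. So every term is non-negative.

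Suppose that all terms vanish. Words of any other length also vanish at $1$, for weight reasons. Since the $e_i$ generate $\mathfrak u$, all derivatives of $b$ vanish at $1$. Hence $b=0$, a contradiction. ∎

**Proposition 2.** *If $c^\nu_{\lambda\mu}\neq0$, then there is a $\varphi\in\mathbb P(\lambda,\mu;\nu)$ with $\varphi(\exp e)\neq0$.*

*Proof.* By Theorem 1, $\mathbb P(\lambda,\mu;\nu)$ is a finite intersection of subspaces, each of which is spanned by a subset of $\mathcal B$. Hence it is itself spanned by a subset of $\mathcal B$. This subset is non-empty by Proposition 1, and Lemma 2 applies to any of its elements. ∎

**Remark.** The closure of $\{\exp(ze)o : z\in\mathbb C\}$ is the flag variety of a principal $\mathfrak{sl}_2$. On it,
$$s_\varphi(\exp(z_1e),\exp(z_2e))=\varphi(\exp e)\,(z_1-z_2)^M,\qquad M=\mathrm{ht}(\lambda+\mu-\nu).$$
This is the singular vector from the Introduction. For $\mathrm{SL}_n$ the curve is the family of osculating flags used in [18].

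### 2.2 The main result

**Definition 2.** A connected reductive subgroup $K\subset G$ is **compatible** if $B_K=K\cap B$ and $B_K^-=K\cap B^-$ are opposite Borel subgroups of $K$.

Every connected reductive subgroup is compatible for a suitable choice of $B$ and $T$. We put $T_K=K\cap T$ and $U_K=K\cap U$, with Lie algebras $\mathfrak t_K$ and $\mathfrak u_K$. We write $\bar\lambda=\lambda|_{T_K}$, and $\mathbb W_{\bar\lambda}$ for the irreducible $K$-module of highest weight $\bar\lambda$.

Restricting functions from $G\times G$ to $K\times K$ gives a $K$-equivariant map
$$\mathrm{res}:\mathbb V_\lambda\otimes\mathbb V_\mu\longrightarrow\mathbb W_{\bar\lambda}\otimes\mathbb W_{\bar\mu}.$$
Since $U_KB_K^-$ is dense in $K$, we have
$$\mathrm{res}(s_\varphi)\neq0\iff\varphi|_{U_K}\neq0.\tag{1}$$

We use the following facts from [9]. An element of $\mathfrak u$ is regular nilpotent if and only if all its simple root components are non-zero. A regular nilpotent element lies in only one Borel subalgebra. The regular nilpotent elements form one conjugacy class, which is open and dense in the nilpotent cone.

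**Lemma 3.** *Suppose that $K$ is compatible and that its Lie algebra $\mathfrak k$ contains a regular nilpotent element of $\mathfrak g$. Then the $e_i$ can be rescaled so that $e\in\mathfrak u_K$.*

*Proof.* Let $e'\in\mathfrak u_K$ be the sum of simple root vectors of $K$, and complete it to an $\mathfrak{sl}_2$-triple $(e',h,f')$ with $h\in\mathfrak t_K$. The $K$-orbit of $e'$ is dense in the nilpotent cone of $\mathfrak k$. The elements of this cone that are regular in $\mathfrak g$ form a non-empty, open and $K$-stable subset. So $e'$ is regular in $\mathfrak g$, and the triple is principal in $\mathfrak g$.

The non-negative eigenspaces of $\mathrm{ad}\,h$ therefore span a Borel subalgebra, all of whose simple roots take the value $2$ on $h$. This subalgebra contains $e'$, so it is the Lie algebra of $B$. Since $h\in\mathfrak t$, the eigenspace for the eigenvalue $2$ is $\bigoplus_i\mathbb Ce_i$. Hence $e'=\sum_ia_ie_i$, and all $a_i$ are non-zero by regularity. ∎

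**Theorem 2 (Main result 1).** *For a compatible subgroup $K\subset G$ the following are equivalent.*

**(a)** *$\mathfrak k$ contains a regular nilpotent element of $\mathfrak g$.*

**(b)** *Whenever $c^\nu_{\lambda\mu}\neq0$, there is a singular vector $s\in\mathbb V_\lambda\otimes\mathbb V_\mu$ of weight $\nu$ with $\mathrm{res}(s)\neq0$.*

*If these conditions hold, then*
$$\mathbb V_\nu\subset\mathbb V_\lambda\otimes\mathbb V_\mu\quad\Longrightarrow\quad\mathbb W_{\bar\nu}\subset\mathbb W_{\bar\lambda}\otimes\mathbb W_{\bar\mu}.$$

*Proof.* Assume (a) and normalize the $e_i$ as in Lemma 3, so that $\exp e\in U_K$. Proposition 2 gives a $\varphi\in\mathbb P(\lambda,\mu;\nu)$ with $\varphi(\exp e)\neq0$. By (1), $\mathrm{res}(s_\varphi)\neq0$, which proves (b).

Since $\mathrm{res}$ is $K$-equivariant, $\mathrm{res}(s_\varphi)$ is fixed by $U_K$ and has weight $\bar\nu$. It therefore generates a copy of $\mathbb W_{\bar\nu}$. This proves the last statement.

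Now assume (b) and fix $i$. The space $\mathbb C[U]_{\alpha_i}$ is spanned by the homomorphism $\xi_i:U\to\mathbb C$ with $\xi_i(x_j(t))=\delta_{ij}t$. Choose a dominant $\lambda$ with $\lambda_i\ge1$. Then $2\lambda-\alpha_i$ is dominant and
$$\mathbb P(\lambda,\lambda;2\lambda-\alpha_i)=\mathbb C\,\xi_i.$$
By (b) and (1), $\xi_i$ does not vanish on $U_K$. So the $\alpha_i$-component is a non-zero linear form on $\mathfrak u_K$. This holds for every $i$, and hence a general element of $\mathfrak u_K$ is regular in $\mathfrak g$. ∎

**Corollary 1.** *Let $K$ be as in Theorem 2(a). If $\mathbb V_\nu\subset\mathbb V_{\lambda^1}\otimes\dots\otimes\mathbb V_{\lambda^r}$, then*
$$\mathbb W_{\bar\nu}\subset\mathbb W_{\bar\lambda^1}\otimes\dots\otimes\mathbb W_{\bar\lambda^r}.$$
*In particular, the conjecture of Belkale and Kumar holds.*

*Proof.* We use induction on $r$, the case $r=1$ being trivial. For $r\ge2$ there is a dominant $\tau$ with
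$$\mathbb V_\tau\subset\mathbb V_{\lambda^1}\otimes\dots\otimes\mathbb V_{\lambda^{r-1}}\qquad\text{and}\qquad\mathbb V_\nu\subset\mathbb V_\tau\otimes\mathbb V_{\lambda^r}.$$
Apply the induction hypothesis to the first inclusion and Theorem 2 to the second.

Now let $G$ be semisimple and simply connected, and let $\sigma$ be a diagram automorphism. It preserves $B$, $B^-$ and $T$, and it permutes the $e_i$. By [20], $K=G^\sigma$ is connected, reductive and compatible. Its Lie algebra contains $e$, which is regular nilpotent. The conjecture is the case $\nu=0$. ∎

**Remark.** A simple group with a non-trivial diagram automorphism is simply laced. For such groups the proof uses only Lusztig's case of Theorem 1.

### 2.3 Examples

We use Bourbaki's numbering and denote the fundamental weights of $G$ and $K$ by $\omega_i$ and $\varpi_i$.

1. For $F_4\subset E_6$, the restrictions are
$$\bar\omega_1=\bar\omega_6=\varpi_4,\qquad\bar\omega_3=\bar\omega_5=\varpi_3,\qquad\bar\omega_4=\varpi_2,\qquad\bar\omega_2=\varpi_1.$$
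The product $\mathbb V_{\omega_1}\otimes\mathbb V_{\omega_1}$ has highest weights $2\omega_1,\omega_3,\omega_6$, and $\mathbb V_{\omega_1}\otimes\mathbb V_{\omega_6}$ has highest weights $\omega_1+\omega_6,\omega_2,0$. So $\mathbb W_{\varpi_4}\otimes\mathbb W_{\varpi_4}$ contains modules of dimensions $324,273,26,52$ and $1$. These add up to $26^2$.

2. The theorem also covers subgroups that are not fixed groups of diagram automorphisms, such as $G_2\subset\mathrm{Spin}_7$. For simple $G$, the semisimple subgroups that satisfy (a) were listed by Dynkin [5].

3. The last statement of Theorem 2 can fail without (a). Let $K=\mathrm{SL}_2\subset\mathrm{SL}_3$ belong to the first simple root. Then $\mathbb V_{\omega_1}\otimes\mathbb V_{\omega_2}$ has an invariant. The restricted weights are $\varpi_1$ and $0$, and their product has none.

## 3. Multiplication of matrix polynomials

In this chapter $G=\mathrm{GL}_n$, and $\lambda,\mu,\nu$ are partitions. So $c^\nu_{\lambda\mu}$ is the Littlewood–Richardson coefficient. Instead of restricting a singular vector, we square it and integrate.

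### 3.1 The setup

Let $V=\mathbb C^n$. There are classical multiplicity free decompositions [15]:
$$A=\mathrm{Sym}(S^2V)=\bigoplus_{\ell(\lambda)\le n}A_\lambda,\qquad A_\lambda\cong\mathbb V_{2\lambda},$$
$$A'=\mathrm{Sym}(\Lambda^2V)=\bigoplus_{2\ell(\lambda)\le n}A'_\lambda,\qquad A'_\lambda\cong\mathbb V_{\lambda\cup\lambda}.$$
Here $\lambda\cup\lambda$ repeats every part of $\lambda$. We write $A_\lambda\cdot A_\mu$ for the span of all products, and $\lambda'$ for the conjugate partition.

We regard $A$ as the ring of polynomials on quadratic forms. Let $q$ be the standard form and $O(n)\subset\mathrm{GL}_n(\mathbb R)$ its compact stabilizer.

**Lemma 4.** *Fix an isomorphism $A_\lambda\cong\Gamma(\mathcal O(2\lambda))$. There is a constant $\kappa_\lambda\neq0$ such that evaluation at $q$ corresponds to*
$$f\longmapsto\kappa_\lambda\int_{O(n)}f(k)\,dk.$$

*Proof.* Evaluation at $q$ and the integral are both $O(n)$-invariant functionals on $\mathbb V_{2\lambda}$. The space of such functionals has dimension at most one, because a Borel subgroup has a dense orbit on the quadratic forms.

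Evaluation at $q$ is non-zero, because the $G$-orbit of $q$ is dense. The integral is non-zero as well. Indeed, let $f_0\in\Gamma(\mathcal O(\lambda))$ be the section that equals $1$ on $U$. It is real on $\mathrm{GL}_n(\mathbb R)$ and $f_0(1)=1$, so $f_0^2$ has positive integral. ∎

### 3.2 The product rule

**Theorem 3 (Main result 2).** *For partitions with at most $n$ parts,*
$$A_\nu\subset A_\lambda\cdot A_\mu\iff\mathbb V_{2\nu}\subset\mathbb V_{2\lambda}\otimes\mathbb V_{2\mu}\iff c^\nu_{\lambda\mu}\neq0.$$
*For partitions with at most $n/2$ parts,*
$$A'_\nu\subset A'_\lambda\cdot A'_\mu\iff\mathbb V_{\nu\cup\nu}\subset\mathbb V_{\lambda\cup\lambda}\otimes\mathbb V_{\mu\cup\mu}\iff c^\nu_{\lambda\mu}\neq0.$$

*Proof.* We proceed in three steps.

**1. The known implications.** In each line the first condition clearly implies the second. The saturation theorem of Knutson and Tao [8] states that $c^{N\nu}_{N\lambda,N\mu}\neq0$ for some $N\ge1$ implies $c^\nu_{\lambda\mu}\neq0$. So the second condition implies the third in the first line. The same holds in the second line, since $(\lambda\cup\lambda)'=2\lambda'$ and Littlewood–Richardson coefficients are invariant under conjugation.

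**2. Symmetric matrices.** Let $c^\nu_{\lambda\mu}\neq0$. The space $\mathbb P(\lambda,\mu;\nu)$ is defined over $\mathbb R$, so it contains a non-zero $\varphi$ with real coefficients. View $s=s_\varphi$ as a function on $G\times G$.

This function is real on $\mathrm{GL}_n(\mathbb R)^2$. Indeed, it is real on the dense subset where both arguments lie in $U(\mathbb R)B^-(\mathbb R)$. It does not vanish identically on $O(n)^2$, because $\mathrm{GL}_n(\mathbb R)=O(n)B^-(\mathbb R)$ is Zariski dense in $G$.

The square $s^2$ is a section of $\mathcal O(2\lambda)\boxtimes\mathcal O(2\mu)$, and it is a singular vector of weight $2\nu$. Regard it as an element of $A_\lambda\otimes A_\mu$, and let $F\in A_\lambda\cdot A_\mu$ be its image under multiplication. Lemma 4, applied in each variable, gives
$$\boxed{\;F(q)=\kappa_\lambda\kappa_\mu\int_{O(n)}\int_{O(n)}s(k_1,k_2)^2\,dk_1\,dk_2\neq0.\;}$$
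So $F$ is a non-zero singular vector of weight $2\nu$ in $A$. Since $A$ is multiplicity free, $F$ generates $A_\nu$.

**3. Skew matrices.** Let $M_k$ be the permutation module of the symmetric group $S_{2k}$ on the perfect matchings of $2k$ points. It is the direct sum of the irreducible modules $[2\lambda]$ with $|\lambda|=k$. Taking the union of two matchings defines a map
$$m:\mathrm{Ind}_{S_{2k}\times S_{2j}}^{S_{2k+2j}}(M_k\boxtimes M_j)\longrightarrow M_{k+j}.$$

The Schur–Weyl functor $M\mapsto V^{\otimes2k}\otimes_{S_{2k}}M$ is exact and turns induction products into tensor products. It takes $M_k$ to $\mathrm{Sym}^k(S^2V)$, the summand $[2\lambda]$ to $A_\lambda$, and $m$ to the multiplication of $A$.

On the stabilizer of a matching, the sign character is $-1$ on the flip of a pair and $+1$ on the interchange of two pairs. So the same functor takes $M_k\otimes\mathrm{sgn}$ to $\mathrm{Sym}^k(\Lambda^2V)$, the summand $[2\lambda]\otimes\mathrm{sgn}$ to $A'_{\lambda'}$, and $m\otimes\mathrm{sgn}$ to the multiplication of $A'$.

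Now consider the condition
$$[2\nu]\subset m\bigl(\mathrm{Ind}([2\lambda]\boxtimes[2\mu])\bigr),\tag{2}$$
which does not involve $n$. It is equivalent to $A_\nu\subset A_\lambda\cdot A_\mu$ whenever these three modules are non-zero. It is also equivalent to $A'_{\nu'}\subset A'_{\lambda'}\cdot A'_{\mu'}$ whenever those three modules are non-zero.

By the first two steps, applied with $n$ large, (2) holds if and only if $c^\nu_{\lambda\mu}\neq0$. Since $c^\nu_{\lambda\mu}=c^{\nu'}_{\lambda'\mu'}$, the second line follows. ∎

### 3.3 Zonal polynomials

Let $P^{(\alpha)}_\lambda$ be the Jack symmetric functions and write
$$P^{(\alpha)}_\lambda P^{(\alpha)}_\mu=\sum_\nu f^\nu_{\lambda\mu}(\alpha)\,P^{(\alpha)}_\nu.$$
Up to positive factors, the cases $\alpha=2$ and $\alpha=\frac12$ are the real and the quaternionic zonal polynomials.

**Corollary 2.** *For $\alpha=2$ and $\alpha=\frac12$, the coefficient $f^\nu_{\lambda\mu}(\alpha)$ is positive if $c^\nu_{\lambda\mu}\neq0$, and it is zero otherwise.*

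*Proof.* The passage from Theorem 3 to this statement is the argument of [17]. Take $n$ large. Let $v_\lambda\in A_\lambda^*$ be evaluation at $q$, and choose inner products that are invariant under the unitary group.

The matrix coefficient of $v_\lambda$ with itself is a positive multiple of the zonal spherical function given by $P^{(2)}_\lambda$, see [15, Chapter VII]. The product of two such functions is the matrix coefficient of $v_\lambda\otimes v_\mu$. Every isotypic component of this vector is fixed by $O(n)$. Hence $f^\nu_{\lambda\mu}(2)$ is a positive multiple of the squared norm of its component of type $\mathbb V_{2\nu}^*$.

The functional $v_\lambda\otimes v_\mu$ is multiplication followed by evaluation at $q$. So this component is non-zero if and only if $A_\nu\subset A_\lambda\cdot A_\mu$, and Theorem 3 applies.

Finally, the duality of [15, VI.10] shows that $f^\nu_{\lambda\mu}(\frac12)$ is a positive multiple of $f^{\nu'}_{\lambda'\mu'}(2)$. ∎

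**Example.** Take $\lambda=\mu=(1)$, so that $A_{(1)}=S^2V$. The product $A_{(1)}\cdot A_{(1)}$ is $\mathbb V_{(4)}\oplus\mathbb V_{(2,2)}$. Accordingly,
$$P^{(\alpha)}_{(1)}P^{(\alpha)}_{(1)}=P^{(\alpha)}_{(2)}+\frac{2\alpha}{1+\alpha}P^{(\alpha)}_{(1,1)}.$$
The second component comes from the square of the first order singular vector $\varphi=\xi_1$.

## Outlook

Three questions are left open.

1. Theorem 2 shows that the restriction map on singular vectors is non-zero, but it does not determine its rank.
2. Stanley's conjecture predicts the conclusion of Corollary 2 for every real $\alpha>0$. Our proof integrates over a compact group and says nothing about other values of $\alpha$.
3. Step 2 of the proof of Theorem 3 only needs a real singular vector to square. For split groups without the saturation property, there are spherical components of tensor products that cannot be reached by squaring. We do not know which of these occur in products of spherical functions.
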